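\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Prb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calK}{\mathcal K}
\newcommand{\calT}{\mathcal T}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
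\newcommand{\up}[1]{\langle #1\rangle}

\title[Hidden samples and average-case monotone complexity]
{Hidden samples and average-case monotone complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that explicit monotone functions are hard on average for monotone
circuits under the uniform distribution.  Rossman proved such a result for
monotone $\mathsf{NC}^1$, and the case of circuits was left open.  For every
$s\ge n$ we construct a monotone function of $n$ variables, in $\mathsf{NP}$,
with which no monotone circuit of size $s$ agrees on more than a
$\frac12+O\bigl((\log s\log\log s)^2/\sqrt n\bigr)$ fraction of the inputs.
In particular, achieving any constant advantage can require size
$\exp(\Omega(n^{1/4}/\log n))$.

For monotone formulas we obtain the bound $\frac12+O(\log s/\sqrt n)$.  At
polynomial size this is optimal up to a constant factor, and at constant
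advantage it gives size $2^{\Omega(\sqrt n)}$.  Both proofs replace a planted
minterm by a random sample, and then hide the sample in the fluctuations of a
uniform input.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound for monotone circuits is usually proved by exhibiting two
distributions, one on accepted inputs and one on rejected inputs, which no
small circuit separates.  This is the pattern of Razborov's approximation
method and of its later refinements
\cite{razborov,andreev,alonboppana,harnikraz,ckr,cgrss,rao}.  The two
distributions are typically very different: the accepted inputs are minterms,
and the rejected inputs are much denser.  The resulting bounds therefore say
little about a single product distribution.  For the uniform distribution, the
natural question is whether some explicit monotone $f$ satisfies
$$
  \Prb_{x\in\{0,1\}^n}[C(x)=f(x)]\le 0.99
$$
for every monotone circuit $C$ of polynomial size.

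Rossman came close to this in two ways.  In \cite{rossmanclique}, he showed
that small monotone circuits cannot detect $k$-cliques in random graphs at two
different threshold densities simultaneously.  In \cite{rossmannc1}, he proved
correlation bounds under the uniform distribution against monotone
$\mathsf{NC}^1$, that is, against monotone formulas of polynomial size.  His
bound on the agreement is $\frac12+n^{-1/2+\eps}$ for any fixed $\eps>0$.  The
corresponding problem for circuits was left open.  As far as we know, no
explicit superpolynomial lower bound for monotone circuits was known at
constant error under any product distribution.

In this note we solve the problem, with an exponential lower bound.  We also
determine the optimal correlation for formulas of polynomial size.

The idea can be stated briefly.  Let $G$ be a uniform input and let $f$ be a
monotone DNF with about one satisfied term on average.  A circuit correlated
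with $f$ must react when a random term is added to $G$.  We show that it then
reacts at least as strongly when a suitable random sample is added instead.
If the sample has far fewer than $\sqrt n$ elements and its location is hidden,
then adding it barely changes the distribution of $G$.  Hence the circuit
cannot react to either.

\subsection{The hidden-sample method}

The method has three parts.  In the first two, $S$ is the graph of a random
word in $\Sigma^k$, any $2r$ coordinates of which are uniform and independent.
We view $S$ as a subset of $[k]\times\Sigma$ with one point in each row.

The first part is a \emph{hitting theorem for circuits}.  If $W$ is a Bernoulli
sample with an expected $O(r\log(kr))$ points in each row, and $C$ is a
monotone circuit of size $s$, then
$$
  \Prb[C(S)=1]\le\Prb[C(W)=1]+O(s2^{-r}).
$$
The additive form of this inequality matters, since we shall apply it when the
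two probabilities differ by roughly $n^{-1/2}$.

The second part is a \emph{weighted theorem for formulas}.  Here two random
points in each row suffice, however large $k$ and $r$ are, and the error term
is $2\sqrt{s2^{-r}}$.  We expand an importance weight by degree and truncate
it.  The terms decay geometrically with their degree, and at each leaf of the
formula only the top degree survives.

The third part is a \emph{hiding theorem}.  We place exponentially many
overlapping copies of $[k]\times\Sigma$ among the $n$ variables, and let $f$
accept when some copy contains the graph of a codeword.  A sample with $L$
points per row, planted in a random copy, moves the uniform distribution by
only about $kL/\sqrt n$ in total variation.

\subsection{Ranked spreadness and earlier work}

Our method has a parallel in Carenini's work on ranked spreadness \cite{carenini},
which builds on the robust daisies of Goldberg, Gur, and Saraogi \cite{ggs}.
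There a structured query set is simulated by a random sample after a kernel has
been fixed.  The simulation has two forms.  One is a hitting bound whose
exponent is proportional to the mass of a subfamily.  The other is an
importance-weighted estimator, controlled by a geometric series that does not
depend on the width.  Our first two parts resemble these forms, with a planted minterm in
place of the query set.  We cannot invoke the theorems of \cite{carenini}
directly, because geometric decay of one-coordinate marginals is impossible for
sets as large as ours.  In our weighted argument the decay is by degree
instead.

Several ingredients are not ours.  The gate-by-gate approximation in
Section~\ref{sec:hitting} is the robust-sunflower method of Rossman
\cite{rossmanclique}.  It was combined with limited independence by Cavalar,
Kumar, and Rossman \cite{ckr}, following Harnik and Raz \cite{harnikraz}.
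Adding random noise to a fixed random input already appears in
\cite{rossmanclique}, where the noise is statistically visible and so produces
a second distribution.  Truncating a likelihood ratio comes from
pseudo-calibration \cite{bhkkmp}, and the cancellation at a leaf is of the kind
used by de Rezende, Potechin, and Risse \cite{drpr} in proof complexity.  Our
functions combine Andreev's polynomial function \cite{andreev} with a DNF in
the style of Talagrand \cite{talagrand}.

\subsection{Application to average-case lower bounds}

We call a family $f_{n,s}$ \emph{explicit} if the statement $f_{n,s}(x)=1$ is
an $\mathsf{NP}$ predicate of $x$ and $\lceil\log s\rceil$.  In the following
results, $x$ is uniform in $\{0,1\}^n$ and all implied constants are absolute.

\begin{theorem}[Correlation bound for circuits]
\label{thm:circuits}
There is $c_0>0$ such that, whenever $2\le n\le s\le2^{c_0n^{1/4}/\log n}$,
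there is an explicit monotone function $f_{n,s}:\{0,1\}^n\to\{0,1\}$ for which
every monotone circuit $C$ of size at most $s$ satisfies
$$
  \Prb[C(x)=f_{n,s}(x)]
  \le\frac12+O\left(\frac{(\log s\,\log\log s)^2}{\sqrt n}\right).
$$
\end{theorem}

Thus circuits of size $2^{n^{\eps}}$ have advantage at most
$n^{-1/2+2\eps+o(1)}$, and advantage $0.01$ can require size
$\exp(\Omega(n^{1/4}/\log n))$.  For formulas, the dependence on $\log s$
becomes linear.

\begin{theorem}[Correlation bound for formulas]
\label{thm:formulas}
There is $c_0>0$ such that, whenever $2\le n\le s\le2^{c_0\sqrt n}$, there is
an explicit monotone function $g_{n,s}:\{0,1\}^n\to\{0,1\}$ for which every
monotone formula $C$ with at most $s$ leaves satisfies
$$
  \Prb[C(x)=g_{n,s}(x)]\le\frac12+O\left(\frac{\log s}{\sqrt n}\right).
$$
\end{theorem}

In particular, advantage $0.01$ can require monotone formula size
$2^{\Omega(\sqrt n)}$ and monotone depth $\Omega(\sqrt n)$.

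O'Donnell and Wimmer \cite{ow} proved that every monotone function has
agreement $\frac12+\Omega(\log n/\sqrt n)$ with a constant, a variable, or
majority.  Majority has monotone formulas of polynomial size \cite{valiant}.
Hence, for $s=n^a$ with $a$ a large constant, the advantage in
Theorem~\ref{thm:formulas} is optimal up to a constant factor.  The advantage
in Theorem~\ref{thm:circuits} is then optimal up to a factor
$O(\log n\,(\log\log n)^2)$.

An argument of Rossman \cite{rossmannc1} extends the result to circuits with
negations.

\begin{corollary}
\label{cor:negations}
In the setting of Theorem~\ref{thm:circuits}, every circuit of size at most $s$
with at most $t$ negation gates agrees with $f_{n,s}$ with probability at most
$\frac12+O\bigl(2^t(\log s\log\log s)^2/\sqrt n\bigr)$.
\end{corollary}

For quasipolynomial size, this allows $\frac12\log n-O(\log\log n)$ negations
with no restriction on depth.  For recent worst-case bounds with more
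negations, see Karde\c{s} \cite{kardes}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the results that we quote.
Section~\ref{sec:hitting} proves the hitting theorem for circuits and the
weighted theorem for formulas.  Section~\ref{sec:hiding} constructs the hard
functions and proves the hiding theorem.  Section~\ref{sec:correlation} chooses
the parameters and derives the results stated above.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are to base $2$.  We identify an input in $\{0,1\}^U$ with a subset
of $U$.  A monotone circuit has $\wedge$ and $\vee$ gates of fan-in two, and
its inputs are variables or constants.  Its size is its number of gates.  A
formula is a circuit whose underlying graph is a tree.

For a family $\calF$ of subsets of $U$, let $\up{\calF}$ be the family of sets
containing some member of $\calF$.  We write $W\sim\Bin(U,q)$ when $W$ contains
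each element of $U$ independently with probability $q$.  The \emph{graph} of a
word $c\in\Sigma^k$ is $S_c=\{(i,c_i):i\in[k]\}$.  The $i$th \emph{row} of
$W\subseteq[k]\times\Sigma$ is $W_i=\{y:(i,y)\in W\}$.  A random word is
\emph{$d$-wise uniform} if any $d$ of its coordinates are uniform and
independent.  A uniform word of a linear code with dual distance greater than
$d$ has this property.

We need the spread lemma of Alweiss, Lovett, Wu, and Zhang \cite{alwz} with its
optimal dependence on the failure probability.  The form below follows from
Bell's version \cite{bell} of the Park--Pham theorem \cite{parkpham}, since the
support of a random set as in the statement is not $\theta$-small.

\begin{lemma}[Spread lemma]
\label{lem:spread}
There is an absolute integer constant $A\ge1$ with the following property.  Let
$P$ be a random subset of a finite set $U$ such that $|P|\le h$ always, where
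$h\ge2$, and $\Prb[F\subseteq P]\le\theta^{|F|}$ for every $F\subseteq U$.
Suppose that $0<\eps\le\frac12$ and $A\theta\log(h/\eps)\le q\le\frac12$.  Then
$W\sim\Bin(U,q)$ contains a set in the support of $P$ with probability at least
$1-\eps$.
\end{lemma}

We also use two inequalities for a uniform random set $G$; see
\cite[Chapters 6 and 8]{alonspencer}.  Harris's inequality states that
$\Cov(u(G),v(G))\ge0$ for increasing real functions $u,v$.  Together with
Janson's inequality, it gives the following estimate.

\begin{lemma}[Harris--Janson]
\label{lem:janson}
Let $\calF$ be a family of $k$-element sets and put $\lambda=|\calF|2^{-k}$.
Let $\Delta$ be the sum of $2^{-|F\cup F'|}$ over ordered pairs of distinct
intersecting members of $\calF$.  Then
$$
  (1-2^{-k})^{|\calF|}\le\Prb[G\notin\up{\calF}]\le e^{-\lambda+\Delta/2}.
$$
\end{lemma}

Finally, we need good codes over a fixed alphabet.  The next lemma describes
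the one-point codes of degree $3g$ on the Garcia--Stichtenoth tower \cite{gs}
over $\F_{512^2}$, whose $j$th level has genus at most $g=512^j$.  They are
constructed in polynomial time in \cite{saksd}.

\begin{lemma}[Algebraic-geometry codes]
\label{lem:ag}
Let $j\ge1$, $g=512^j$, and $k=511g$.  There is a linear code of length $k$
over $\F_{2^{18}}$ with dimension at most $3g+1$, minimum distance at least
$k-3g$, and dual distance greater than $g$.  A generator matrix can be computed
in time polynomial in $k$.
\end{lemma}

\section{Random hitting for circuits and formulas}
\label{sec:hitting}

We first treat circuits.  Fix a set $U$ of size $N$, an integer $r\ge1$, and
$\eps\in(0,\frac12]$.  Let $S$ be a random subset of $U$ and let
$W\sim\Bin(U,q)$.  Until Section~\ref{subsec:weighted}, we assume that
\begin{equation}
\label{eq:setup}
  \Prb[F\subseteq S]\le p^{|F|}\quad\text{whenever }|F|\le2r,
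  \qquad
  2Ap\log(2r/\eps)\le q\le\tfrac12 .
\end{equation}

The first lemma replaces a family by its kernels, halving the width.

\begin{lemma}[Kernel extraction]
\label{lem:kernel}
Let $\calF$ be a family of sets of size at most $2r$, and let
$$
  \calK(\calF)=
  \bigl\{K\subseteq U:\ |K|\le r,\ \Prb[K\cup W\in\up{\calF}]\ge1-\eps\bigr\}.
$$
Then, writing $\calK=\calK(\calF)$,
$$
  \Prb[S\in\up{\calF}\setminus\up{\calK}]\le2^{-r},
  \qquad
  \Prb[W\in\up{\calK}\setminus\up{\calF}]\le\eps(1+Nq)^r .
$$
\end{lemma}

\begin{proof}
For $K\in\calK$ we have
$$
  \Prb[K\subseteq W,\ W\notin\up{\calF}]
  =q^{|K|}\,\Prb[K\cup W\notin\up{\calF}]\le\eps q^{|K|}.
$$
Since $\sum_{|K|\le r}q^{|K|}\le(1+Nq)^r$, the second inequality follows.

For the first, let $\calE$ be the event $S\in\up{\calF}\setminus\up{\calK}$,
and suppose that $\Prb[\calE]>2^{-r}$.  On $\calE$, choose $F(S)\in\calF$ with
$F(S)\subseteq S$.  Let $K$ maximize
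$$
  \phi(K)=(2p)^{-|K|}\,\Prb[\calE\text{ and }K\subseteq F(S)].
$$
Then $\phi(K)\ge\phi(\emptyset)>2^{-r}$.  In particular $\phi(K)>0$, so
$|K|\le2r$.  Now \eqref{eq:setup} gives $\phi(K)\le2^{-|K|}$, and hence
$|K|<r$.

Condition on $\calE$ and $K\subseteq F(S)$, and let $P=F(S)\setminus K$ be the
petal.  For every $F$ disjoint from $K$, the maximality of $K$ gives
$$
  \Prb[F\subseteq P]=(2p)^{|F|}\frac{\phi(K\cup F)}{\phi(K)}\le(2p)^{|F|}.
$$
For other $F$ this probability is zero.  By Lemma~\ref{lem:spread}, $W$
contains a petal with probability at least $1-\eps$, so $K\in\calK$.  But with
positive probability $\calE$ holds and $K\subseteq S$.  This contradicts the
definition of $\calE$.
\end{proof}

The second lemma is a hitting bound with exponent proportional to the mass of
the family, as in \cite{ggs,carenini}.  It is what allows us to compare two
probabilities that are close to each other.

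\begin{lemma}[Hitting in proportion to mass]
\label{lem:mass}
Let $\calA$ be a family of sets of size at most $r$, and put
$\tau=\Prb[S\in\up{\calA}]$.  Then $\Prb[W\notin\up{\calA}]\le\eps^{\tau/2}$.
Consequently,
$$
  \Prb[S\in\up{\calA}]\le\Prb[W\in\up{\calA}]+\sqrt\eps .
$$
\end{lemma}

\begin{proof}
We may assume that $\tau>0$.  Take $M=\lceil1/\tau\rceil\le2/\tau$ disjoint
copies of $U$.  Sample $S$ conditioned on $S\in\up{\calA}$, choose a member of
$\calA$ inside it, and let $P$ be the image of that member in a uniformly
random copy.  A nonempty set $F$ can lie in $P$ only if it lies in one copy and
$|F|\le r$.  In that case
$$
  \Prb[F\subseteq P]\le\frac{p^{|F|}}{\tau M}\le p^{|F|}.
$$
Apply Lemma~\ref{lem:spread} to the union of the copies.  The samples in
different copies are independent, so $\Prb[W\notin\up{\calA}]^M\le\eps$.  This
proves the first claim.  The function $\tau\mapsto1-\eps^{\tau/2}$ is concave
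and vanishes at $0$.  On $[0,1]$ it is therefore at least
$\tau(1-\sqrt\eps)$, which proves the second claim.
\end{proof}

\begin{theorem}[Hitting for circuits]
\label{thm:hitting}
Under \eqref{eq:setup}, every monotone circuit $C$ on $U$ of size at most $s$
satisfies
$$
  \Prb[C(S)=1]\le\Prb[C(W)=1]+s2^{-r}+s\eps(1+Nq)^r+\sqrt\eps .
$$
\end{theorem}

\begin{proof}
We attach to each node $v$ a family $\calA_v$ of sets of size at most $r$.  A
variable $u$ receives $\{\{u\}\}$, the constant $1$ receives $\{\emptyset\}$,
and the constant $0$ receives the empty family.  If $v$ is a gate with children
$v_1,v_2$, put
$$
  \calF_v=
  \begin{cases}
    \calA_{v_1}\cup\calA_{v_2}, & v=v_1\vee v_2,\\
    \{F_1\cup F_2:\ F_1\in\calA_{v_1},\ F_2\in\calA_{v_2}\}, & v=v_1\wedge v_2,
  \end{cases}
$$
and let $\calA_v=\calK(\calF_v)$.  Thus $\up{\calF_v}$ is the union or the
intersection of $\up{\calA_{v_1}}$ and $\up{\calA_{v_2}}$, according to the
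type of $v$.  Let $\calA$ be the family at the output.

Suppose that $S\notin\up{\calF_v}\setminus\up{\calA_v}$ for every gate $v$.  By
induction, $S\in\up{\calA_v}$ for every node $v$ that accepts $S$.  Similarly,
suppose that $W\notin\up{\calA_v}\setminus\up{\calF_v}$ for every gate $v$.
Then every node $v$ with $W\in\up{\calA_v}$ accepts $W$.
Lemma~\ref{lem:kernel} and a union bound give
\begin{align*}
  \Prb[C(S)=1]&\le\Prb[S\in\up{\calA}]+s2^{-r},\\
  \Prb[W\in\up{\calA}]&\le\Prb[C(W)=1]+s\eps(1+Nq)^r .
\end{align*}
Lemma~\ref{lem:mass} connects the two inequalities.
\end{proof}

\subsection{The weighted theorem for formulas}
\label{subsec:weighted}

The sample in Theorem~\ref{thm:hitting} is denser than $S$ by a factor that
grows with $r$.  For formulas, importance weighting reduces this factor to two.

\begin{theorem}[Weighted comparison for formulas]
\label{thm:weighted}
Let $|\Sigma|=Q\ge3$ and $1\le r\le k/2$.  Let $c$ be a $2r$-wise uniform word
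in $\Sigma^k$.  Let $W\subseteq[k]\times\Sigma$ have independent rows, each a
uniform two-element subset of $\Sigma$.  Then every monotone formula $C$ on
$[k]\times\Sigma$ with at most $s$ leaves satisfies
$$
  \Prb[C(S_c)=1]\le\Prb[C(W)=1]+2\sqrt{s2^{-r}} .
$$
\end{theorem}

\begin{proof}
Take $c$ and $W$ to be independent, with laws $\mu$ and $\nu$.  For $i\in[k]$
and $T\subseteq[k]$, put
$$
  \psi_i=\frac Q2\,\one_{\{c_i\in W_i\}}-1,
  \qquad
  \psi_T=\prod_{i\in T}\psi_i .
$$
The sum of all the $\psi_T$ is the importance weight
$(Q/2)^k\one_{\{S_c\subseteq W\}}$.  We keep only the terms of degree at most
$r$.  For a set $X$ of words and a set $Y$ of samples, define
$$
  \Phi(X,Y)=\E\Bigl[\one_X(c)\one_Y(W)\sum_{|T|\le r}\psi_T\Bigr].
$$
This quantity is additive when $X\times Y$ is partitioned into rectangles.

\emph{Geometric decay.}
Let $u_1,\ldots,u_{Q-1}$ be an orthonormal basis for the real functions of mean
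zero on $\Sigma$, with the uniform measure.  Then
$Q\one_{\{y=z\}}-1=\sum_ju_j(y)u_j(z)$.  Writing
$\bar u_j(B)=\frac12\sum_{z\in B}u_j(z)$, we obtain
$\psi_i=\sum_ju_j(c_i)\bar u_j(W_i)$.  For a uniform pair of distinct symbols
$z,z'$, we have $\E[u_j(z)u_l(z')]=-\one_{\{j=l\}}/(Q-1)$.  It follows that the
$\bar u_j(W_i)$ have mean zero, and
$$
  \E[\bar u_j(W_i)\bar u_l(W_i)]=\sigma^2\one_{\{j=l\}},
  \qquad
  \sigma^2=\frac12\Bigl(1-\frac1{Q-1}\Bigr)\le\frac12 .
$$
Set $v_j=\bar u_j/\sigma$.  For $\mathbf j\in[Q-1]^T$, let
$u_{T,\mathbf j}=\prod_{i\in T}u_{j_i}(c_i)$ and
$v_{T,\mathbf j}=\prod_{i\in T}v_{j_i}(W_i)$.  Then
$$
  \psi_T=\sigma^{|T|}\sum_{\mathbf j}u_{T,\mathbf j}\,v_{T,\mathbf j}.
$$
The functions $v_{T,\mathbf j}$ are orthonormal because the rows of $W$ are
independent.  The functions $u_{T,\mathbf j}$ with $|T|\le r$ are orthonormal
because $c$ is $2r$-wise uniform.  In both systems, $T=\emptyset$ gives the
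constant function.  Let $\calT$ be any family of sets with
$1\le\ell\le|T|\le r$.  The inequalities of Cauchy--Schwarz and Bessel give
\begin{equation}
\label{eq:decay}
  \Bigl|\E\Bigl[\one_X(c)\one_Y(W)\sum_{T\in\calT}\psi_T\Bigr]\Bigr|
  \le\sigma^{\ell}\sqrt{\Var(\one_X)\Var(\one_Y)} .
\end{equation}

\emph{The root.}
Let $X=\{c:C(S_c)=1\}$ and $Y=\{W:C(W)=0\}$.  Put $\alpha=\mu(X)$ and
$\gamma=1-\nu(Y)$, so that our aim is to bound $\alpha-\gamma$.  By
\eqref{eq:decay} with $\ell=1$ and the arithmetic--geometric mean inequality,
\begin{equation}
\label{eq:root}
\begin{aligned}
  \Phi(X,Y)
  &\ge\alpha(1-\gamma)-\sqrt{\alpha(1-\gamma)\cdot(1-\alpha)\gamma}\\
  &\ge\alpha(1-\gamma)-\frac{\alpha(1-\gamma)+(1-\alpha)\gamma}2
  =\frac{\alpha-\gamma}2 .
\end{aligned}
\end{equation}

\emph{The leaves.}
Following Karchmer and Wigderson \cite{kw}, pass the rectangle $X\times Y$ down
the formula.  We maintain that each node accepts the graphs of all its words
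and rejects all its samples.  At an $\vee$ gate, split the words according to
the first child accepting them.  At a $\wedge$ gate, split the samples
according to the first child rejecting them.  This partitions $X\times Y$ into
at most $s$ rectangles $X_t\times Y_t$, one for each leaf $t$.

A constant leaf receives an empty rectangle.  If $t$ is labelled by the
variable $(i,y)$, then $c_i=y$ and $y\notin W_i$ throughout $X_t\times Y_t$, so
$\psi_i=-1$ there.  The terms indexed by $T$ and $T\cup\{i\}$ then cancel
whenever $i\notin T$ and $|T|<r$.  On $X_t\times Y_t$ we therefore have
$$
  \sum_{|T|\le r}\psi_T=\sum_{|T|=r,\ i\notin T}\psi_T .
$$
By \eqref{eq:decay}, $\Phi(X_t,Y_t)\le\sigma^r\sqrt{\mu(X_t)\nu(Y_t)}$.  The
rectangles are disjoint, so $\sum_t\mu(X_t)\nu(Y_t)\le1$.  Summing over the
leaves and using Cauchy--Schwarz gives $\Phi(X,Y)\le\sigma^r\sqrt s$.  Together
with \eqref{eq:root}, this proves the theorem.
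\end{proof}

With Lemma~\ref{lem:ag}, this theorem also gives a strongly exponential
worst-case lower bound for monotone formulas.  Such a bound was first proved,
by a different method, by Pitassi and Robere \cite{pr}.

\section{Hiding the sample}
\label{sec:hiding}

We now build a function for which both the planted word and the sample occur
inside nearly typical inputs.

\begin{definition}[Admissible code]
Let $k\ge4$.  A code $\calC\subseteq\Sigma^k$ is \emph{admissible} if
$|\calC|\le2^{k/4}$, its minimum distance is at least $3k/4$, and each
coordinate of a uniform codeword is uniform in $\Sigma$.
\end{definition}

Fix an admissible code $\calC$, write $Q=|\Sigma|$, and let $n\ge2k^2Q$.  Let
$m$ be the largest power of two with $kmQ\le n$.  Then
\begin{equation}
\label{eq:m}
  m\ge\frac n{2kQ}\ge k .
\end{equation}
Identify $[k]\times\F_m\times\Sigma$ with a subset of the $n$ variables.  An
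\emph{address} $a\in\F_m^k$ determines an embedding
$$
  \iota_a:[k]\times\Sigma\longrightarrow[k]\times\F_m\times\Sigma,
  \qquad
  \iota_a(i,y)=(i,a_i,y).
$$

We next choose the addresses.  Let $J$ be an integer within distance $1$ of
$2^k\ln2/|\calC|$, and put $\lambda=J|\calC|2^{-k}$.  Then
\begin{equation}
\label{eq:J}
  2^{3k/4-1}\le J\le2^k,
  \qquad
  |\lambda-\ln2|\le2^{-3k/4},
  \qquad
  \lambda\le1 .
\end{equation}
List the polynomials over $\F_m$ of degree less than $k$ by reading their
coefficients as base-$m$ digits, with the constant term least significant.
Evaluate the first $J$ of them at $k$ fixed distinct points, and let
$\calJ\subseteq\F_m^k$ be the resulting set of $J$ addresses.

\begin{lemma}[Spread addresses]
\label{lem:addresses}
For every $a\in\calJ$ and $T\subseteq[k]$, at most $Jm^{-|T|}$ addresses in
$\calJ\setminus\{a\}$ agree with $a$ on $T$.
\end{lemma}

\begin{proof}
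Let $j=|T|$, and cut the list into consecutive runs of length $m^j$.  Within a
run, the coefficients of degree at least $j$ are fixed and the other
coefficients take all values.  By interpolation, exactly one polynomial in each
run agrees with $a$ on $T$.  The first $J$ polynomials meet
$\lceil Jm^{-j}\rceil$ runs, and in one of these the polynomial is that of $a$.
The required number is therefore at most $\lceil Jm^{-j}\rceil-1$.
\end{proof}

A \emph{witness} is a set $\iota_a(S_c)$ with $a\in\calJ$ and $c\in\calC$.
There are $J|\calC|$ witnesses, each of size $k$.  Let $Z(x)$ be the number of
witnesses contained in the input $x$, and define
$$
  f_{\calC}(x)=\min\{Z(x),1\}.
$$
This function is monotone.  From now on, $G$ denotes a uniform subset of the
$n$ variables, so that $\E Z(G)=\lambda$.

\begin{lemma}[Balance]
\label{lem:balance}
We have $\bigl|\E f_{\calC}(G)-\frac12\bigr|=O(k^2/n+2^{-k/2})$.
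\end{lemma}

\begin{proof}
We bound the quantity $\Delta$ in Lemma~\ref{lem:janson}.  Two distinct
witnesses with the same address have a union of size at least $7k/4$.  Such
pairs contribute at most
$$
  J|\calC|^2\,2^{-7k/4}=\lambda|\calC|2^{-3k/4}\le2^{-k/2}.
$$
Now consider $(a,c)$ and $(a',c')$ with $a\ne a'$, and let $I$ be the set of
$i$ with $a_i=a_i'$ and $c_i=c_i'$.  If $I\ne\emptyset$, the pair contributes
$2^{-2k+|I|}$, and $2^{|I|}$ is at most twice the number of nonempty subsets of
$I$.  For a fixed nonempty $T$, at most $|\calC|^2/Q$ pairs of codewords agree
on $T$.  By Lemma~\ref{lem:addresses} and \eqref{eq:m}, pairs with different
addresses contribute at most
$$
  2\cdot2^{-2k}\sum_{T\ne\emptyset}J^2m^{-|T|}\frac{|\calC|^2}Q
  =\frac{2\lambda^2}Q\Bigl(\bigl(1+\tfrac1m\bigr)^k-1\Bigr)
  \le\frac{4k}{mQ}\le\frac{8k^2}n .
$$
Thus $\Delta\le2^{-k/2}+8k^2/n$.  The claim follows from
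Lemma~\ref{lem:janson} and \eqref{eq:J}.
\end{proof}

For a function $C$ of the $n$ variables, an input $x$, and an address $a$,
define the \emph{restriction}
$$
  C_{x,a}(R)=C\bigl(x\cup\iota_a(R)\bigr),
  \qquad R\subseteq[k]\times\Sigma .
$$
It is obtained by renaming some variables and setting the others to constants.
Hence restrictions of a monotone circuit or formula are monotone circuits or
formulas of no greater size.

\begin{theorem}[Hiding]
\label{thm:hiding}
Let $W\subseteq[k]\times\Sigma$ be a random set with independent, identically
distributed rows, and let $W'$ be an independent copy.  Suppose that
$$
  \beta:=\E\,2^{|W_1\cap W_1'|}\le\min\{2^{1/4},\,1+b/Q\}.
$$
Let $C$ be a monotone Boolean function of the $n$ variables, let $c$ be uniform
in $\calC$, and let $\eta\ge0$.  Suppose that every restriction of $C$
satisfies
\begin{equation}
\label{eq:comparison}
  \Prb[C_{x,a}(S_c)=1]\le\Prb[C_{x,a}(W)=1]+\eta .
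\end{equation}
Then
$$
  \Cov\bigl(C(G),f_{\calC}(G)\bigr)\le\eta+2^{-k/4}+k\sqrt{b/n}.
$$
\end{theorem}

\begin{proof}
Let $a$ be uniform in $\calJ$, with $G,a,c,W$ independent.

\emph{Planting a witness.}
For a fixed set $R$, the law of $G\cup R$ has density
$2^{|R|}\one_{\{R\subseteq G\}}$ with respect to the uniform measure.
Averaging over witnesses gives
\begin{equation}
\label{eq:planted}
  \E\,C\bigl(G\cup\iota_a(S_c)\bigr)=\frac{\E[C(G)Z(G)]}\lambda .
\end{equation}

\emph{Planting a sample.}
Put $R=\iota_a(W)$.  The law of $G\cup R$ has density
$$
  \rho(x)=\E_R\bigl[2^{|R|}\one_{\{R\subseteq x\}}\bigr],
$$
which is the importance-weighted estimator of \cite{carenini} at sampling
density $\frac12$.  Let $R'=\iota_{a'}(W')$ be an independent copy of $R$.  The
sets $R$ and $R'$ can meet only in rows where $a$ and $a'$ agree, so
$$
  \E\rho(G)^2=\E\,2^{|R\cap R'|}=\E\,\beta^{|\{i:\,a_i=a_i'\}|}.
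$$
The event $a=a'$ contributes $\beta^k/J\le2^{1-k/2}$, by \eqref{eq:J}.  By
Lemma~\ref{lem:addresses}, the event $a\ne a'$ contributes
\begin{align*}
  \sum_{T\subseteq[k]}(\beta-1)^{|T|}\,\Prb[a\ne a',\ a_T=a'_T]
  &\le\Bigl(1+\frac{\beta-1}m\Bigr)^k\\
  &\le1+\frac{2(\beta-1)k}m\le1+\frac{4bk^2}n .
\end{align*}
Here we used $(\beta-1)k/m\le1$ and \eqref{eq:m}.  Since $\E\rho(G)=1$ and
$\Var C(G)\le\frac14$, it follows that
\begin{equation}
\label{eq:hidden}
\begin{aligned}
  \E\,C(G\cup R)-\E\,C(G)&=\Cov\bigl(C(G),\rho(G)\bigr)\\
  &\le\tfrac12\sqrt{2^{1-k/2}+4bk^2/n}
  \le2^{-k/4}+k\sqrt{b/n}.
\end{aligned}
\end{equation}

\emph{Comparison.}
Average \eqref{eq:comparison} over $x=G$ and $a$.  By \eqref{eq:planted} and
\eqref{eq:hidden},
$$
  \frac{\Cov(C(G),Z(G))}\lambda\le\eta+2^{-k/4}+k\sqrt{b/n}.
$$
Finally, $Z-f_{\calC}=\max\{Z-1,0\}$ is increasing.  Harris's inequality gives
$\Cov(C,f_{\calC})\le\Cov(C,Z)$, and $\lambda\le1$ completes the proof.
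\end{proof}

\section{Correlation bounds}
\label{sec:correlation}

For Boolean functions $C$ and $f$ of a uniform input,
\begin{equation}
\label{eq:agreement}
\begin{aligned}
  \Prb[C=f]
  &=\tfrac12+2\bigl(\E C-\tfrac12\bigr)\bigl(\E f-\tfrac12\bigr)+2\Cov(C,f)\\
  &\le\tfrac12+\bigl|\E f-\tfrac12\bigr|+2\Cov(C,f).
\end{aligned}
\end{equation}
It therefore remains to choose a code and a sample in each of the two cases.

The codes will be linear, with generator matrices computable in polynomial
time.  The integer $J$ can be computed from an approximation to $\ln2$.  A
certificate for $f_{\calC}(x)=1$ consists of the index of an address and a
codeword, so the resulting functions are explicit.  By decreasing $c_0$, we may
assume in both proofs that $n$, and hence $s$, is sufficiently large.

\subsection{Circuits}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
Put
$$
  r=2\lceil\log s\rceil,\qquad
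  L=10Ar\lceil\log r\rceil,\qquad
  \eps=r^{-4r}.
$$
Let $Q$ be the least power of two with $Q\ge8L^2$, and let $k=8r\log Q$.  Then
$k,L=O(r\log r)$.  Since $r$ is large, $k\le Q$ and $kL\le r^3$.  Moreover,
$k^2Q=O(r^4\log^4r)$, so $2k^2Q\le n$ when $c_0$ is small.

Let $\calC$ be a Reed--Solomon code of length $k$ and dimension $2r$ over
$\Sigma=\F_Q$.  It has $2^{k/4}$ words and minimum distance
$k-2r+1\ge3k/4$, and a uniform codeword is $2r$-wise uniform.  Thus $\calC$ is
admissible.  Define $f_{n,s}=f_{\calC}$.

Let $W\sim\Bin([k]\times\Sigma,q)$ with $q=L/Q$.  Since
$\log(2r/\eps)\le5r\log r$, condition \eqref{eq:setup} holds for $S=S_c$ with
$p=1/Q$.  Here $Nq=kL$, so $\eps(1+Nq)^r\le2^{-r}$, and also
$\sqrt\eps\le2^{-r}$.  Let $C$ be a monotone circuit of size at most $s$.  By
Theorem~\ref{thm:hitting}, its restrictions satisfy \eqref{eq:comparison} with
$$
  \eta=(2s+1)2^{-r}\le3/s .
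$$
Next, $\beta=(1+q^2)^Q\le e^{L^2/Q}$ and $L^2/Q\le\frac18$.  Hence
$\beta\le2^{1/4}$ and $\beta\le1+2L^2/Q$.  Theorem~\ref{thm:hiding}, with
$b=2L^2$, gives
\begin{equation}
\label{eq:cov-circuits}
  \Cov(C,f_{n,s})\le\frac4s+\frac{\sqrt2\,kL}{\sqrt n}
  =O\left(\frac{(\log s\log\log s)^2}{\sqrt n}\right).
\end{equation}
By Lemma~\ref{lem:balance}, $|\E f_{n,s}-\frac12|=O(k/\sqrt n)$.  The theorem
follows from \eqref{eq:agreement}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:negations}]
We follow the argument of \cite{rossmannc1}.  Write $f=f_{n,s}$, and let
$\delta$ be the upper bound in \eqref{eq:cov-circuits}.  The function $f$ is
not constant, and every function $h$ satisfies
\begin{equation}
\label{eq:conditional}
  \E[h\mid f=1]-\E[h\mid f=0]=\frac{\Cov(h,f)}{\Var f}.
\end{equation}
By Harris's inequality, this is nonnegative for increasing $h$.  Strassen's
theorem \cite{strassen} therefore gives random sets $G_0\subseteq G_1$ such
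that $G_i$ is uniform on $f^{-1}(i)$.  If $h$ is a monotone circuit of size at
most $s$, then \eqref{eq:conditional} shows that
$\Prb[h(G_0)\ne h(G_1)]\le\delta/\Var f$.

Let $C$ have size at most $s$ and $t$ negation gates, listed in topological
order.  For $0\le i<t$, let $v_i$ be the node feeding the $(i+1)$st negation,
and let $v_t$ be the output.  For $w\in\{0,1\}^i$, replace the first $i$
negation gates by the constants $w$.  Then $v_i$ is computed by a monotone
circuit $h_w$ of size at most $s$.  There are $2^{t+1}-1$ such circuits.

Suppose that $C(G_0)\ne C(G_1)$, and take the least $i$ with
$v_i(G_0)\ne v_i(G_1)$.  The first $i$ negations take the same values $w$ on
both inputs, so $h_w(G_0)\ne h_w(G_1)$.  A union bound and
\eqref{eq:conditional} give $\Cov(C,f)\le(2^{t+1}-1)\delta$.  Now apply
\eqref{eq:agreement}.
\end{proof}

\subsection{Formulas}

\begin{proof}[Proof of Theorem~\ref{thm:formulas}]
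Let $g$ be the least power of $512$ with $g\ge8\lceil\log s\rceil$.  Let
$\calC$ be the code from Lemma~\ref{lem:ag}, so that $Q=2^{18}$ and
$k=511g=O(\log s)$.  We have $|\calC|\le2^{72g}\le2^{k/4}$, the minimum
distance is at least $508g\ge3k/4$, and a uniform codeword is $g$-wise uniform.
Thus $\calC$ is admissible.  Also $2k^2Q\le n$ when $c_0$ is small.  Define
$g_{n,s}=f_{\calC}$.

Let $W$ be the sample of Theorem~\ref{thm:weighted}, and put
$r=g/2\ge4\log s$.  Let $C$ be a monotone formula with at most $s$ leaves.  Its
restrictions satisfy \eqref{eq:comparison} with
$\eta=2\sqrt{s2^{-r}}\le2/s$.  For independent uniform two-element subsets of
$\Sigma$,
$$
  \beta=1+\E|W_1\cap W_1'|+\Prb[W_1=W_1']
  =1+\frac4Q+\frac2{Q(Q-1)}\le1+\frac5Q\le2^{1/4}.
$$
Theorem~\ref{thm:hiding}, with $b=5$, gives
$$
  \Cov(C,g_{n,s})\le\frac3s+\frac{\sqrt5\,k}{\sqrt n}
  =O\left(\frac{\log s}{\sqrt n}\right).
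$$
Lemma~\ref{lem:balance} and \eqref{eq:agreement} complete the proof.
\end{proof}

The gap between the two theorems comes from the number of sampled points in
each row.  The weighted argument needs two.  The hitting argument needs at
least about $\log s$, because its failure probability must survive a union
bound over the gates.  We do not know whether the exponent $1/4$ for circuits
can be raised to $1/2$.  Nor do we know whether a superpolynomial lower bound
at constant error holds for a monotone function in $\mathsf P$, or for
$k$-clique at a single threshold.

\end{document}
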